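\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\overline\Omega}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title[Wrinkling of plates of arbitrary shape]{Wrinkling of F\"oppl-von K\'arm\'an plates of arbitrary shape: sharp energy asymptotics and selection of wavelengths}
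\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a F\"oppl-von K\'arm\'an plate of arbitrary shape under in-plane boundary loads, as its effective thickness $\eps$ tends to $0$. We assume that the load can be carried in strict tension and that the limiting tension field is Lipschitz and nondegenerate. No symmetry is required, and no regularity of the boundary of the wrinkled region.

For a free plate the minimal energy exceeds that of tension field theory by $\K\eps+o(\eps)$, where $\K$ is obtained by solving a one-dimensional problem on each tension ray. We also identify the corresponding $\Gamma$-limit. For a simply supported or clamped plate whose wrinkles reach the edge the linear law fails: the excess is $\K_\partial\,\eps|\log\eps|$ to leading order, with $\K_\partial$ an explicit boundary integral. Finally we prove that the optimal wavelengths of a free plate are quantized: on almost every ray, the limiting wavenumbers of minimizers form a discrete sequence.
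\end{abstract}
\maketitle
\tableofcontents
\noindent{\bf AMS Classification Numbers (2020):} 49J45, 74K20, 74K15, 74G65.

\section*{Introduction}

A very thin plate pulled along its edge does not sustain compression. It forms fine wrinkles instead, and the stress rearranges into a state of pure tension. Tension field theory describes this state by a convex problem and locates the wrinkled region (\cite{P}, \cite{CMM}). It says nothing about the energy or the wavelength of the wrinkles, which are decided at the next order in the thickness (\cite{CM}, \cite{DSV}).

Maddalena, Percivale and Tomarelli \cite{MPT} studied a F\"oppl-von K\'arm\'an plate of thickness $h$ under general boundary loads $h^\alpha f$, and identified the limit $h\to0$ for $\alpha\ge2$. Wrinkling occurs for $\alpha<2$. In that range they showed that the scaled energy may be unbounded from below, and they built oscillating configurations for a simplified model in which the in-plane displacement is frozen.

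When both displacements are free, the wrinkling regime has been analyzed in symmetric situations. Bella and Kohn \cite{BK1} proved that the excess energy of a radially stretched annulus (the Lam\'e problem) is of the order of the thickness. They chose this geometry because their method needs the relaxed solution explicitly. The sharp prefactor and the $\Gamma$-limit were obtained by Bella \cite{B} and Bella and Marziani \cite{BM} for a periodic model problem, and recently by Marziani \cite{M} for the annulus, using Fourier series in the direction of symmetry. Non-symmetric configurations are the usual ones in experiments (see e.g.\ \cite{CM}, \cite{L}), but to our knowledge not even the order of the excess energy was known for a general tension field.

In this paper we remove the symmetry, and we treat free, simply supported and clamped plates. Put $\eps=h^{1-\alpha/2}$. Let $M_\eps$ be the scaled minimal energy, $M_0$ the energy of the tension field and $B$ the bending modulus. In the wrinkled region the limit stress is $s\,\tau\otimes\tau$, and the wrinkles absorb a strain $m$ in the direction orthogonal to $\tau$. The integral lines of $\tau$ are segments, called rays; $d\theta$ denotes the force carried by an infinitesimal bundle of rays. We prove the following.

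\smallskip\noindent
i) For a free plate $M_\eps=M_0+\K\eps+o(\eps)$ (Theorem \ref{free}), where
\begin{equation}\label{K}
\K=\int P(R)\,d\theta(R),\qquad
P(R)=2\sqrt B\,\inf\Big\{\sum_j\|a_j'\|_{L^2(R)}\|s^{3/2}a_j\|_{L^2(R)}:\ \sum_ja_j^2=\frac m{s^2}\Big\},
\end{equation}
and the infimum runs over sequences in $H^1(R)$.

\smallskip\noindent
ii) For a simply supported or clamped plate with $C^2$ boundary (Theorem \ref{supported}),
\begin{equation}\label{Kb}
M_\eps=M_0+(\K_\partial+o(1))\,\eps|\log\eps|,\qquad
\K_\partial=2\sqrt B\int_{\partial\Om}m\sqrt s\,|\tau\cdot\n|\,d\mathcal H^1 .
\end{equation}
If $m=0$ on $\partial\Om$, the expansion in i) holds for these plates too.

\smallskip\noindent
iii) On almost every ray, minimizers of the free plate use in the limit only a discrete sequence of wavenumbers $\kappa_js/\sqrt\eps$ (Theorem \ref{discrete}). We are not aware of such a result even for the annulus.

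\smallskip
The hypotheses are listed in Definition \ref{regular}. The substantial one is that the stress and the strain of the limiting convex problem are Lipschitz. This is their exact regularity in the Lam\'e problem. We verify it in non-symmetric examples, but we do not prove it for all loads. Regions where the stress vanishes altogether are excluded.

The paper is organized as follows. In Section \ref{s1} we prove existence of minimizers and convergence of the wrinkling strain. We also observe that the equilibrium equations give the wrinkled region canonical local coordinates, which replace the symmetry. Section \ref{s2} is devoted to the limit problem. The use of a convex functional of measures and the mollification of squared amplitudes come from \cite{BM}, and the refinement of wrinkles near their tips from \cite{BK1}. Section \ref{s3} treats the free plate. The lower bound uses phase-space measures (\cite{LiP}), and the upper bound removes oscillating errors by in-plane correctors, as in convex integration (\cite{LeP}, \cite{CHI}). Section \ref{s4} treats supported edges. A logarithm caused by coarsening away from a clamped edge already appears in the scaling law for hanging drapes \cite{BK2}; the sharp constant turns out to be given by the ground state of the hydrogen atom. Section \ref{s5} contains the quantization theorem and the examples.

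\smallskip\noindent
\textit{Notation.} $a\odot b=\frac12(a\otimes b+b\otimes a)$, $\cof$ is the cofactor matrix and $\n$ the outer normal. $\|\cdot\|$ is the $L^2$ norm and $\rho_\delta$ the standard radial mollifier. We write $a\approx b$ when $a/b$ lies between two positive constants.

\section{Safe loads and tension fields}\label{s1}

Let $\Om\subset\R^2$ be a bounded connected Lipschitz open set, $f\in L^2(\partial\Om,\R^2)$, $E>0$ and $-1<\nu<1/2$. Set
\[
\E(u)=\tfrac12(Du+Du^T),\qquad \DD(u,w)=\E(u)+\tfrac12Dw\otimes Dw,
\]
\[
J(A)=\frac E{2(1-\nu^2)}\big(|A|^2+2\nu\det A\big),\qquad B=\frac E{12(1-\nu^2)}.
\]
The F\"oppl-von K\'arm\'an energy of \cite{MPT}, with thickness $h$, in-plane load $h^\alpha f$ and no transverse load, takes at $(h^\alpha u,h^{\alpha/2}w)$ the value $h^{1+2\alpha}\G_\eps(u,w)$, where $\eps=h^{1-\alpha/2}$ and
\[
\G_\eps(u,w)=\int_\Om J(\DD(u,w))\,dx+\frac{\eps^2}{12}\int_\Om J(D^2w)\,dx-\int_{\partial\Om}f\cdot u\,d\mathcal H^1 .
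\]
Let $M^i_\eps$ be the infimum of $\G_\eps$ over $H^1(\Om,\R^2)\times\A^i$, where $\A^0=H^2_0$, $\A^1=H^2\cap H^1_0$ and $\A^2=H^2$ describe clamped, simply supported and free plates.

A symmetric field $\sigma$ \emph{balances} $f$ if $\int_\Om\sigma:\E(v)=\int_{\partial\Om}f\cdot v$ for all $v\in H^1(\Om,\R^2)$. In analogy with masonry (\cite{GG}), we call $f$ \emph{safe} if it is balanced by a field $\bar\sigma$ which is continuous and positive definite on $\bOm$.

\begin{proposition}[\textbf{existence}]
If $f$ is safe, $M^i_\eps$ is attained for all $\eps>0$ and $i=0,1,2$.
\end{proposition}
\begin{proof}
We have
\[
\G_\eps(u,w)=\int_\Om J(\DD)-\bar\sigma:\DD+\tfrac12\bar\sigma Dw\cdot Dw+\tfrac{\eps^2}{12}J(D^2w).
\]
Along a minimizing sequence $\DD$, $Dw$ and $D^2w$ are therefore bounded in $L^2$. So $Dw$ is compact in $L^4$ and $\E(u)$ is bounded in $L^2$. We conclude by Korn's inequality and lower semicontinuity.
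\end{proof}

Tension field theory minimizes $\int_\Om J(\E(u)+\mu)-\int_{\partial\Om}f\cdot u$ over $u$ and over symmetric fields $\mu\ge0$. A \emph{tension field} is a solution $(u_0,\mu,\sigma)$ of the optimality conditions
\[
\sigma=J'(A_0)\ \text{ balances } f,\qquad A_0:=\E(u_0)+\mu,\qquad \sigma\ge0,\quad\mu\ge0,\quad\sigma:\mu=0 .
\]
Its energy is $M_0=-\int_\Om J(A_0)$. Completing the square gives
\begin{equation}\label{excess}
\G_\eps(u,w)-M_0=\int_\Om J(\DD(u,w)-A_0)+\frac12\int_\Om\sigma Dw\cdot Dw+\frac{\eps^2}{12}\int_\Om J(D^2w).
\end{equation}
We call these three nonnegative terms the stretching, tension and bending terms. A \emph{tension line} is an open segment in $\Om$ at each point of which $\sigma$ annihilates the normal to the segment.

\begin{definition}\label{regular}
A tension field is \emph{regular} if $\sigma$ and $\mu$ are Lipschitz on $\bOm$, $\sigma\neq0$ at every point of $\bOm$, and no tension line has both ends on $\partial\Om$.
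\end{definition}

The last condition is automatic if $f$ is safe and $\Om$ is simply connected. Indeed such a line would cut $\Om$ in two, so $\sigma$ and $\bar\sigma$ would transmit the same normal force across it. This force is zero for $\sigma$ and positive for $\bar\sigma$.

\smallskip
\emph{From now on we assume that $f$ is safe and admits a regular tension field.}
\smallskip

The functions $s=\Tr\sigma>0$, $m=\Tr\mu$ and $q=m/s^2$ are Lipschitz on $\bOm$. On $Z=\{\det\sigma=0\}$ we have
\[
\sigma=s\,\tau\otimes\tau,\qquad\mu=m\,\e\otimes\e,
\]
with $\tau,\e$ orthonormal and Lipschitz up to sign. The \emph{wrinkled region} is the open set $W=\{x\in\Om:q(x)>0\}\subset Z$.

In $W$ the equation $\dv\sigma=0$ splits into $\partial_\tau\tau=0$ and $\dv(s\tau)=0$. Thus the integral lines of $\tau$ are straight, and both $\tau$ and $s\e$ are curl free. Near each point of $\bOm$ where $q>0$ we obtain $C^{1,1}$ coordinates $(t,\theta)$ with
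\begin{equation}\label{chart}
Dt=\tau,\qquad D\theta=s\e,\qquad\partial_t=\partial_\tau,\qquad\partial_\theta=s^{-1}\partial_\e,\qquad dA:=dt\,d\theta=s\,dx .
\end{equation}
Two such charts differ only by signs and additive constants. A \emph{ray} is a maximal integral line of $\tau$ in $W$. Rays are tension lines, so $q$ vanishes at one end at least of each ray. The set $W$ is a countable union of coordinate rectangles, each crossed at most once by any ray. Hence the rays have a Borel cross-section, on which $d\theta$ is a measure, and $dA$ is the integral of the length measures of the rays with respect to $d\theta$.

The next lemma shows that all states of low energy absorb the same strain $\mu$. The disintegration along level sets of a gradient is familiar from problems with a convexity constraint (\cite{RC}).

\begin{lemma}\label{slack}
If $\G_\eps(u_\eps,w_\eps)\to M_0$, then $Dw_\eps$ is bounded in $L^2$ and $\frac12\int_\Om SDw_\eps\cdot Dw_\eps\to\int_\Om S:\mu$ for every bounded continuous matrix field $S$ on $\Om$.
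\end{lemma}
\begin{proof}
Since $\bar\sigma-\sigma$ is orthogonal to all fields $\E(u)$, \eqref{excess} gives
\begin{equation}\label{tight}
\frac12\int_\Om\bar\sigma Dw_\eps\cdot Dw_\eps=\int_\Om(\bar\sigma-\sigma):\DD(u_\eps,w_\eps)+o(1)\to\int_\Om\bar\sigma:\mu .
\end{equation}
Along a subsequence $\frac12Dw_\eps\otimes Dw_\eps$ converges weakly to a measure $\mu_1\ge0$ on $\Om$ with $\sigma:\mu_1=0$. It suffices to show that $\mu_1=\mu$, since \eqref{tight} then prevents any loss of mass at $\partial\Om$. The fields $\E(u_\eps)$ are bounded in $L^1$ and $BD(\Om)$ embeds in $L^2$ (\cite{T}). Hence
\[
\mu_1-\mu=\E(v)=g\,\e\otimes\e
\]
for some $v\in L^2$ and some signed measure $g$ carried by $Z$.

\emph{Step 1.} Let $U\Subset\Om$ be an open rectangle. Near $\overline U$ we write $\sigma=\cof D^2\varphi$ with $\varphi\in C^{2,1}$ convex. We claim that
\begin{equation}\label{sweep}
\int F(D\varphi)\,D^2\chi[\tau,\tau]\,dg=0\qquad\text{for all }\chi\in C_c^\infty(U),\ F\in C^\infty(\R^2).
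\end{equation}
Let the index $\delta$ denote convolution with $\rho_\delta$, and put $\psi=\chi F(D\varphi_\delta)$. Then $\int D^2\psi[\tau,\tau]\,dg=\int\cof D^2\psi:\E(v)=0$. On $Z$ we have $D^2\varphi_\delta\,\tau=O(\delta)$. Moreover $|D\rho_\delta|\le C\delta^{-1}\rho_{2\delta}$ and $D^2\varphi\ge0$, so
\[
|D^3\varphi_\delta[\tau,\tau,\cdot]|\le C\delta^{-1}D^2\varphi_{2\delta}[\tau,\tau]=C\delta^{-1}\sigma_{2\delta}\e\cdot\e .
\]
Thus \eqref{sweep} follows as $\delta\to0$, provided $\int\eta\,\sigma_\delta:(\mu+\mu_1)=o(\delta)$ for $\eta\in C_c^\infty(U)$. This holds because $\sigma_\delta-\sigma=o(\delta)$ in $L^2(U)$, the kernel being even, and
\[
\int\eta\,\sigma_\delta:\mu=\int\eta(\sigma_\delta-\sigma):\mu,\qquad
\int\eta\,\sigma_\delta:\E(v)=\int\eta(\sigma_\delta-\sigma):\E(v)=-\int(\sigma_\delta-\sigma)D\eta\cdot v .
\]

\emph{Step 2.} Fix $x_0\in Z\cap\Om$. On the line through $x_0$ with direction $\tau(x_0)$, consider the largest interval in $\Om$ which contains $x_0$ and on which $\sigma\e(x_0)=0$. It may be a point. By Definition \ref{regular} it has an end $y_0\in\Om$. Choose $U\supset[x_0,y_0]$ with its axis on this line.

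The sets $F_p=\{x\in\overline U:D\varphi(x)=p\}$ are convex. Since $D^2\varphi\ne0$, they are points or segments parallel to $\tau$. For $p=D\varphi(x_0)$, and hence for all nearby $p$, the set $F_p$ avoids three closed sides of $U$.

Disintegrate $g$ on $U$ with respect to $D\varphi$ into measures $g_p$ carried by $F_p\cap Z$. Let $I_p$ be the chord of $U$ through $F_p$ with direction $\tau$. By \eqref{sweep}, for almost every $p$ we have $g_p''=0$ on $I_p$, so $g_p$ has an affine density. If $p$ is near $D\varphi(x_0)$, then $F_p$ does not fill $I_p$, and therefore $g_p=0$. So $g=0$ near $x_0$.
\end{proof}

\section{The limit problem}\label{s2}

A \emph{spectrum} is a measure $\omega\ge0$ on $W\times[0,\infty)$ with first marginal $q\,dA$. It describes how the strain is shared among the waves $\sin(\kappa\theta/\sqrt\eps)$, $\kappa\geq0$. Its energy is
\[
\I(\omega)=\inf\Big\{\int(v^2+Bs^3\kappa^2)\,d\omega:\ v\in L^2(\omega),\ \partial_t\omega=2\kappa v\,\omega\ \text{ in every chart}\Big\},
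\]
where $v$ changes sign together with $t$, and $\inf\emptyset=\infty$. We shall use the following standard fact (\cite[Theorem 2.34]{AFP}): if $\omega_n\rightharpoonup\omega$ and $\int v_n^2\,d\omega_n\le C$, then along a subsequence
\begin{equation}\label{lsc}
v_n\omega_n\rightharpoonup v\,\omega,\qquad\int v^2\,d\omega\le\liminf\int v_n^2\,d\omega_n .
\end{equation}

A \emph{mode} is a pair $(a,\kappa)$ with $\kappa>0$, $a\ge0$ and $a,\partial_ta\in L^2(W)$. Its \emph{cost} is
\[
\CC_\kappa(a)=\int_W\big(\kappa^{-2}(\partial_ta)^2+B\kappa^2s^3a^2\big)\,dA .
\]
A \emph{decomposition} is a countable family of modes with $\sum a_j^2=q$. It defines the spectrum $\sum a_j^2\,dA\otimes\delta_{\kappa_j}$, whose energy is at most $\sum\CC_{\kappa_j}(a_j)$ by convexity. These definitions, and the next lemma, apply also on a single ray, with $dt$ in place of $dA$.

\begin{lemma}\label{bins}
Let $\I(\omega)<\infty$. For $\gamma>0$ there is a decomposition with all $\kappa_j\ge\gamma$ and total cost at most $(1+\gamma)^2\I(\omega)+C\gamma^2$. Its spectrum tends weakly to $\omega$ as $\gamma\to0$.
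\end{lemma}
\begin{proof}
Let $\kappa_j=\gamma(1+\gamma)^j$ for $j\geq0$, and $\kappa_{-1}=0$. Let $a_j^2\,dA$ and $V_j^2\,dA$ be the first marginals of $\omega$ and $v^2\omega$ restricted to $\{\kappa_{j-1}\le\kappa<\kappa_j\}$. By Cauchy-Schwarz $|\partial_t(a_j^2)|\le2\kappa_ja_jV_j$, so $|\partial_ta_j|\le\kappa_jV_j$. The claims follow by summation.
\end{proof}

\begin{lemma}\label{rays}
We have $\inf\I=\K$, with $\K$ as in \eqref{K}, and $\K>0$ if $W\ne\emptyset$. If $\I(\omega)=\K<\infty$, then $\omega=\int\omega_R\,d\theta(R)$, where $\omega_R$ is a spectrum of least energy on $R$ for a.e.\ ray $R$.
\end{lemma}
\begin{proof}
On a ray, $\inf_\kappa\CC_\kappa(a)=2\sqrt B\|a'\|\|s^{3/2}a\|$. So, by Lemma \ref{bins}, $P(R)$ is the infimum of the energy among spectra on $R$. Since $|q'|\le2\sum|a_ja_j'|$, we have $P(R)\ge\sqrt B\int_Rs^{3/2}|q'|>0$.

A spectrum of finite energy disintegrates as $\int\omega_R\,d\theta$. Testing its equation with products $\eta(\theta)\zeta(t,\kappa)$ shows that a.e.\ $\omega_R$ satisfies the same equation. Hence $\I(\omega)\ge\K$, and equality forces a.e.\ $\omega_R$ to be optimal.

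Conversely, rescale each ray to $(0,1)$. By \eqref{lsc}, the energy is lower semicontinuous jointly in the spectrum and in the data $(|R|,s,q)\in(0,\infty)\times C[0,1]^2$. For fixed data its sublevel sets are compact, because it controls the second moment in $\kappa$. So minimizers exist and can be selected measurably (\cite{BP}). Their integral with respect to $d\theta$ is a spectrum of energy $\K$.
\end{proof}

For the upper bound we need decompositions into modes which do not resonate with each other.

\begin{definition}
A decomposition is \emph{tame} if the $a_j$ are Lipschitz on $\bOm$, $\kappa_j\to\infty$, and there is a constant $C$ such that the open sets $S_j=\{x\in\Om:a_j(x)>0\}$ satisfy:
\begin{itemize}
\item[(a)] $C^{-1}\le\kappa_j^2q\le C$ and $|Da_j|\le C\kappa_j$ on $S_j$;
\item[(b)] $S_j$ meets at most $C$ other sets $S_l$, and $|\kappa_l-\kappa_j|\ge\kappa_j/C$ for these;
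\item[(c)] $\theta$ has a single-valued branch $\theta_j$ on $S_j$.
\end{itemize}
\end{definition}

\begin{lemma}\label{tame}
We have $\K<\infty$. Every spectrum $\omega$ of finite energy is the weak limit of spectra of tame decompositions whose costs tend to a limit not exceeding $\I(\omega)$.
\end{lemma}
\begin{proof}
We start from the decomposition $(a_j,\kappa_j)$ of Lemma \ref{bins}, with $\gamma<1$ small. Put
\[
N(g)=\int_W\big(g^2+q^2(\partial_tg)^2\big)\,dA,\qquad\|b\|_*=\|b\|+\|\partial_tb\| .
\]

\emph{Step 1: cut-off.} Let $y=(\sum\kappa_j^{-2}a_j^2)^{1/2}$. Then $\partial_ty\in L^2(W)$ and $y\le\sqrt q/\gamma$. For $\eta>0$ set
\[
\psi=\frac\pi2\min\Big\{1,\Big(\frac{y+q}\eta-1\Big)_+\Big\},\qquad b_j=a_j\sin\psi,\qquad g=\cos\psi ,
\]
so that $q=\sum b_j^2+qg^2$. The $b_j$ vanish outside a compact subset $Y$ of $\bOm\cap\{q>0\}$. As $\eta\to0$ we have $g\to0$ in $W$ and
\[
\int_W(y^2+q^2)(\partial_t\psi)^2\le C\int_{W\cap\{q<2\eta\}}(\partial_ty)^2+(\partial_tq)^2\to0 .
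\]
We fix $\eta$ so that $\sum\CC_{\kappa_j}(b_j)\le\sum\CC_{\kappa_j}(a_j)+\gamma$ and $N(g)\le\gamma$.

\emph{Step 2: smoothing.} Cover $Y$ by finitely many charts \eqref{chart} compactly contained in $\bOm\cap\{q>0\}$. Take subordinate Lipschitz functions $\zeta_l$ with $\sum\zeta_l^2\le1$, and equality near $Y$. In each chart the image of $\Om$ is a Lipschitz domain. So we can mollify in the variables $(t,\theta)$ with a kernel $\rho^l_\delta$ supported in a cone, using only values in $\Om$. We choose $\rho^l$ to be the square of a smooth function, and set
\[
\mathcal M b=\sum_l\zeta_l^2\,(\rho_\delta^l*b).
\]
Let $b\ge0$ vanish outside $Y$, with $\|b\|_*<\infty$. By Cauchy-Schwarz, $(\rho_\delta^l*b^2)^{1/2}$ is Lipschitz, and the square of its $t$-derivative is at most $\rho^l_\delta*(\partial_tb)^2$. So it converges to $b$ in $\|\cdot\|_*$ on the support of $\zeta_l$. Hence $(\mathcal Mb^2)^{1/2}\to b$ in $\|\cdot\|_*$, with $\|(\mathcal Mb^2)^{1/2}\|\le C\|b\|$ and $\|(\mathcal Mb^2)^{1/2}\|_*\le C\|b\|_*$. Since $\kappa_j\ge\gamma$, dominated convergence gives
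\[
\sum\CC_{\kappa_j}\big((\mathcal Mb_j^2)^{1/2}\big)\to\sum\CC_{\kappa_j}(b_j)\qquad\text{as }\delta\to0 .
\]

Define $c_j=((1-\gamma)\mathcal Mb_j^2)^{1/2}$ for $j\le n$, and define $g_*\geq0$ by $q=\sum_{j\le n}c_j^2+qg_*^2$. The sum $\sum\mathcal Mb_j^2$ is at most $q+C\delta$ and is supported where $q$ is bounded below. So for small $\delta$ the function $g_*$ is Lipschitz, $\gamma/2\le g_*^2\le1$, and $g_*=1$ near $\{q=0\}$. As $n\to\infty$, $\sum_{j\le n}\mathcal Mb_j^2\to\mathcal M(q-qg^2)$ in the Lipschitz norm. Letting then $\delta\to0$, we get $g_*^2\to\gamma+(1-\gamma)g^2$ in $\|\cdot\|_*$. We can therefore fix $\delta$ and $n$ so that
\[
\sum_{j\le n}\CC_{\kappa_j}(c_j)\le\sum\CC_{\kappa_j}(a_j)+2\gamma,\qquad N(g_*)\le C\gamma .
\]

\emph{Step 3: refinement near $\{q=0\}$.} Since $q$ is Lipschitz, $\bOm\cap\{q>0\}$ has a Whitney covering by small discs $B_l$ of radii $r_l$, with $q\approx r_l$ on $B_l\cap\bOm$, each meeting a bounded number of the others. Take smooth $\xi_l\geq0$ supported in $B_l$ with $\sum\xi_l^2=1$ and $|D^k\xi_l|\le Cr_l^{-k}$ for $k=1,2$. We decompose $qg_*^2$ into the modes $\sqrt q\,g_*\xi_l$, with wavenumbers in $[r_l^{-1/2},2r_l^{-1/2}]$. Their total cost is at most $CN(g_*)$, with $C$ independent of the previous choices. The same construction with $g_*=1$ shows that $\K<\infty$. Condition (a) now holds for all modes.

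\emph{Step 4: phases.} There is $r_0>0$ such that no bounded component of $\R^2\setminus\Om$ fits in a strip of width $2r_0$. If $U$ is a union of open discs of radius $r<r_0$ centered on a line, the components of $U\cap\Om$ are then simply connected. If moreover $U\cap\Om\subset W$, then $\theta$ has a branch on $U\cap\Om$. This gives (c) for the modes of Step 3.

The map $\ell(x)=(\tau\otimes\tau,(x\cdot\e)\e)$ is Lipschitz, is constant along rays, and determines the line containing the ray. Take a finite smooth partition $\sum\chi_k^2=1$ on its range, and replace each $c_j$ by the modes $c_j\chi_k(\ell)$. This changes neither the cost nor the spectrum. If the partition is fine, each new mode is supported in a fixed compact subset of $\bOm\cap\{q>0\}$ and arbitrarily close to one line. So it is supported in a set $U$ as above, and (c) holds.

Finally we perturb the finitely many wavenumbers of these modes so that they become distinct. We then choose those of Step 3 one after the other, at distance at least $r_l^{-1/2}/C$ from the boundedly many wavenumbers already assigned to overlapping modes. This gives (b). The resulting spectra converge weakly to $\omega$ as $\gamma\to0$, provided the other parameters are chosen small, and $n$ large, in terms of $\gamma$.
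\end{proof}

\section{Asymptotic expansion for the free plate}\label{s3}

We associate a measure with $w\in H^2(\Om)$ by a windowed Fourier transform across the rays. Fix an even $\phi\in C_c^\infty(\R)$ with $\int\phi^2=1$, let $\phi_\eps(\theta)=\eps^{-1/8}\phi(\eps^{-1/4}\theta)$, and in a chart set
\[
T_\eps g(t,\theta,\kappa)=(2\pi\sqrt\eps)^{-1/2}\int g(t,\theta')\,\phi_\eps(\theta'-\theta)\,e^{-i\kappa\theta'/\sqrt\eps}\,d\theta' .
\]
Let $\omega_\eps[w]$ be the image of $\frac12|T_\eps\partial_\theta w|^2\,dA\,d\kappa$ under $\kappa\mapsto|\kappa|$. It does not depend on the chart, and for small $\eps$ it is defined over any given compact subset of $W$. Weak convergence refers to test functions in $C_c(W\times[0,\infty))$.

\begin{theorem}[\textbf{free plate}]\label{free}
Let $f$ be safe, with a regular tension field. Then $\eps^{-1}(\G_\eps-M_0)$ $\Gamma$-converges to $\I$, in the following sense.

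i) If $\G_\eps(u_\eps,w_\eps)\le M_0+C\eps$, then a subsequence of $\omega_\eps[w_\eps]$ converges weakly. Any such limit $\omega$ is a spectrum, and along that subsequence
\[
\liminf\eps^{-1}\big(\G_\eps(u_\eps,w_\eps)-M_0\big)\ge\I(\omega).
\]

ii) If $\I(\omega)<\infty$, there are $(u_\eps,w_\eps)$ with $\omega_\eps[w_\eps]\rightharpoonup\omega$ and $\eps^{-1}(\G_\eps(u_\eps,w_\eps)-M_0)\to\I(\omega)$.

\noindent Consequently
\begin{equation}\label{expansion}
M^2_\eps=M_0+\K\eps+o(\eps),
\end{equation}
with $0<\K<\infty$ if $W\neq\emptyset$. If $m=0$ on $\partial\Om$, then \eqref{expansion} holds also for $M^0_\eps$ and $M^1_\eps$.
\end{theorem}

\begin{proof}
\emph{Proof of i).} In a chart put $g=\partial_\theta w_\eps/\sqrt2$ and $z=\partial_tw_\eps/\sqrt{2\eps}$, so that $\partial_tg=\sqrt\eps\,\partial_\theta z$. By \eqref{excess} and Lemma \ref{slack}, the functions $g$, $z$ and $\sqrt\eps\,\partial_\theta g$ are bounded in $L^2$, and $g^2dA\rightharpoonup q\,dA$.

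Plancherel's identity reads $\int|T_\eps g|^2d\kappa=g^2*\phi_\eps^2$, with convolution in $\theta$. Since $\sqrt\eps\|\phi_\eps'\|=O(\eps^{1/4})$, integration by parts gives
\begin{equation}\label{T}
i\kappa\,T_\eps g=T_\eps(\sqrt\eps\,\partial_\theta g)+o(1),\qquad\partial_tT_\eps g=i\kappa\,T_\eps z+o(1)
\end{equation}
in $L^2(dA\,d\kappa)$, locally in $x$. The first relation bounds the second moments of $\omega_\eps[w_\eps]$ in $\kappa$. So a subsequence converges, and the limit $\omega$ has first marginal $q\,dA$. Moreover $|\partial_\theta^2w|\le s^{-2}|D^2w|+C|Dw|$. Hence, for $\zeta\in C_c^\infty(W)$ with $0\le\zeta\le1$,
\[
\int\zeta Bs^3\kappa^2\,d\omega\le\liminf\frac{B\eps}2\int\zeta|D^2w_\eps|^2dx=\liminf\frac\eps{12}\int\zeta J(D^2w_\eps)\,dx .
\]
The equality holds because $\int\zeta\det D^2w_\eps=-\frac12\int\cof D^2\zeta\,Dw_\eps\cdot Dw_\eps$ is bounded.

The second relation in \eqref{T} gives $\partial_t|T_\eps g|^2=2\kappa\operatorname{Re}(i\,\overline{T_\eps g}\,T_\eps z)+o(1)$ in $L^1$, locally in $x$. Thus $\omega_\eps=\omega_\eps[w_\eps]$ satisfies $\partial_t\omega_\eps=2\kappa v_\eps\omega_\eps+o(1)$, with $\int\zeta v_\eps^2\,d\omega_\eps\le\int\zeta|T_\eps z|^2$. By \eqref{lsc}, $\partial_t\omega=2\kappa v\,\omega$ and
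\[
\int\zeta v^2\,d\omega\le\liminf\int\zeta z^2\,dA\le\liminf\frac1{2\eps}\int_\Om\sigma Dw_\eps\cdot Dw_\eps\,dx .
\]
Adding the two inequalities and letting $\zeta\uparrow1$ proves i).

\smallskip
\emph{Proof of ii).} By Lemma \ref{tame}, part i) and a diagonal argument, it suffices to recover the spectrum of a tame decomposition with energy at most $\sum\CC_{\kappa_j}(a_j)$. Constants may now depend on the decomposition. By (b), all sums below have a bounded number of nonzero terms at each point.

\emph{Step 1: the transverse displacement.} Let $\delta=\eps^{2/3}$. Extend $a_j$ to $\R^2$ with Lipschitz constant $C\kappa_j$ and put $\tilde a_j=\rho_\delta*(a_j-2C\kappa_j\delta)_+$. This function vanishes near $\Om\setminus S_j$, tends to $a_j$ in $H^1(\Om)$, and satisfies
\[
0\le a_j^2-\tilde a_j^2\le C\delta,\qquad|D\tilde a_j|\le C\kappa_j,\qquad|D^2\tilde a_j|\le C\kappa_j/\delta .
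\]
Summing over the finitely many $j$ with $\kappa_j^4\le1/\eps$, we define
\begin{equation}\label{w}
w_\eps=2\sqrt\eps\sum_j\kappa_j^{-1}\tilde a_j\sin\Phi_j,\qquad\Phi_j=\kappa_j\theta_j/\sqrt\eps .
\end{equation}
Then
\begin{equation}\label{dw}
\frac{\partial_tw_\eps}{\sqrt\eps}=2\sum_j\frac{\partial_t\tilde a_j}{\kappa_j}\sin\Phi_j,\qquad
\sqrt\eps\,D^2w_\eps=-2s^2\sum_j\kappa_j\tilde a_j\sin\Phi_j\ \e\otimes\e+O(\eps^{1/4}),
\end{equation}
and both expressions are uniformly bounded by (a).

Products of two waves oscillate with the phases $\Psi/\sqrt\eps$, where $\Psi=2\kappa_j\theta_j$ or $\Psi=\kappa_j\theta_j\pm\kappa_l\theta_l$, $l\ne j$. By (a) and (b), on $S_j\cap S_l$ the vector $k=D\Psi$ is a locally constant multiple of $s\e$, with $|k|\approx q^{-1/2}$. In particular $e^{i\Psi/\sqrt\eps}\rightharpoonup0$. By dominated convergence, the sum of the tension and bending terms, divided by $\eps$, tends to $\sum\CC_{\kappa_j}(a_j)$.

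Locally $\partial_\theta w_\eps=2\sum\pm a_j\cos\Phi_j+o(1)$, and the transform $T_\eps$ of the $j$-th term concentrates at $\kappa=\pm\kappa_j$. So $\omega_\eps[w_\eps]\rightharpoonup\sum a_j^2\,dA\otimes\delta_{\kappa_j}$.

\emph{Step 2: the in-plane displacement.} It remains to make the stretching term $o(\eps)$. Expanding the square,
\begin{equation}\label{square}
\tfrac12Dw_\eps\otimes Dw_\eps=s^2\sum_j\tilde a_j^2\,\e\otimes\e+\operatorname{Re}\sum_\Psi e^{i\Psi/\sqrt\eps}\,k\odot(\alpha_\Psi k+\sqrt\eps\,\beta_\Psi)+O(\eps).
\end{equation}
Here $\alpha_\Psi$ is a multiple of $\tilde a_j\tilde a_l$, and $\beta_\Psi$ is a combination of $\tilde a_jD\tilde a_l$ and $\tilde a_lD\tilde a_j$. The coefficients are locally constant and $O(|k|^{-2})$. The omitted modes live in $\{0<q\le C\sqrt\eps\}$, whose measure tends to $0$. Hence the first term in \eqref{square} equals $\mu+o(\sqrt\eps)$ in $L^2$.

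The rays are straight, so $D^2\theta[\tau,\tau]=0$. Therefore $D^2\Psi=k\odot b_\Psi$ with $b_\Psi$ bounded. Put
\begin{equation}\label{G}
G_\Psi=\beta_\Psi+iD\alpha_\Psi+i\alpha_\Psi b_\Psi .
\end{equation}
Given Lipschitz vector fields $H_\Psi$ supported in $S_j\cap S_l$, define
\begin{equation}\label{u}
u_\eps=u_0+\operatorname{Re}\sum_\Psi i\,e^{i\Psi/\sqrt\eps}\big(\sqrt\eps\,\alpha_\Psi k+\eps H_\Psi\big).
\end{equation}
Differentiating and adding \eqref{square}, we obtain in $L^2$
\begin{equation}\label{residual}
\DD(u_\eps,w_\eps)-A_0=\operatorname{Re}\sum_\Psi e^{i\Psi/\sqrt\eps}\big(\sqrt\eps\,k\odot(G_\Psi-H_\Psi)+i\eps\,\E(H_\Psi)\big)+o(\sqrt\eps).
\end{equation}
We have $|k||G_\Psi|\le C$, and each $G_\Psi$ converges in $L^2$ to some $G^0_\Psi$ as $\eps\to0$. Take $H_\Psi\in C_c^\infty(S_j\cap S_l)$ independent of $\eps$, with only finitely many of them nonzero. Then
\[
\limsup\eps^{-1}\|\DD(u_\eps,w_\eps)-A_0\|^2\le C\sum_\Psi\big\||k|(G^0_\Psi-H_\Psi)\big\|^2 .
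\]
The right-hand side can be made arbitrarily small, and a diagonal argument proves ii).

The expansion \eqref{expansion} follows from i), ii) and Lemmas \ref{rays}, \ref{tame}. If $m=0$ on $\partial\Om$, then by (a) the function \eqref{w} has compact support in $\Om$, so it belongs to $\A^0$.
\end{proof}

The proof of i) does not use the stretching term for the final inequality. So the stress $J'(\DD(u_\eps,w_\eps))$ of minimizers equals $\sigma+o(\sqrt\eps)$ in $L^2$.

\section{Simply supported and clamped plates}\label{s4}

If $w=0$ on the edge, wrinkles which reach it must refine on all scales between $1$ and $\eps$. The cost of each scale is governed by the ground state inequality of the hydrogen atom,
\begin{equation}\label{coulomb}
\int_0^\infty\frac{|a|^2}t\,dt\le\|a'\|\,\|a\|\qquad\text{for all }a\in H^1_0(0,\infty).
\end{equation}
It follows from the identity $\|a'-a/t+\lambda a\|^2=\|a'\|^2+\lambda^2\|a\|^2-2\lambda\int|a|^2/t$, and equality holds for $a=te^{-\lambda t}$.

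\begin{theorem}[\textbf{supported edge}]\label{supported}
Let $f$ be safe, with a regular tension field, and let $\partial\Om$ be of class $C^2$. Then for $i=0,1$
\[
\lim_{\eps\to0}\frac{M^i_\eps-M_0}{\eps|\log\eps|}=\K_\partial=2\sqrt B\int_{\partial\Om}m\sqrt s\,|\tau\cdot\n|\,d\mathcal H^1 .
\]
\end{theorem}
\begin{proof}
Put $\Lambda=|\log\eps|$ and $d=\operatorname{dist}(\cdot,\partial\Om)$. Near $\partial\Om$ let $\n=-Dd$ and $c=|\tau\cdot\n|$. On $Z\cap\partial\Om$ we have $sc^2=\sigma\n\cdot\n=\bar\sigma\n\cdot\n>0$. We prove the upper bound for $i=0$ and the lower bound for $i=1$.

\emph{Step 1: a decomposition.} Fix $\eta>0$. Since \eqref{coulomb} is sharp, there is $0\le a\in C_c^\infty(0,\infty)$ with $\int a^2/t=1$ and $\|a'\|\|a\|<1+\eta$. As $\gamma\to0$, the Riemann sums $\gamma\sum_{j\in\mathbb Z}a(e^{\gamma j}t)^2$ tend to $1$ in $C^1_{loc}(0,\infty)$. Normalizing $a$, we find $\gamma>0$ and $\xi\in C_c^\infty(0,\infty)$ with
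\[
\sum_{j\in\mathbb Z}\xi(e^{\gamma j}t)^2=1,\qquad\|\xi'\|\,\|\xi\|\le(1+\eta)\gamma .
\]
Take smooth $\chi_0,\dots,\chi_n\geq0$ with $\sum\chi_l^2=1$, such that $\chi_0=0$ near $\partial\Om\cap\{q\ge\eta\}$ and $\chi_1,\dots,\chi_n$ are supported in small discs centered on this set. For $l\ge1$ we decompose $q\chi_l^2$ into the modes
\[
\big(\sqrt q\,\chi_l\,\xi(e^{\gamma j}d),\ \kappa_le^{\gamma j/2}\big).
\]
As $j\to\infty$, the cost of such a mode tends to
\[
\int_{\partial\Om}q\chi_l^2\big(\kappa_l^{-2}sc^2\|\xi'\|^2+B\kappa_l^2s^4\|\xi\|^2\big)\,d\mathcal H^1 .
\]
We choose $\kappa_l$ nearly optimal at the center of the disc, with $\kappa_l/\kappa_{l'}\notin e^{\gamma\mathbb Z/2}$ for $l\ne l'$. If the discs are small, the sum of these limits over $l$ is at most $(1+2\eta)\gamma\K_\partial$.

We decompose $q\chi_0^2$ as in Steps 3 and 4 of Lemma \ref{tame}, now with a Whitney covering of $W$ at the scale $L=\min\{q,d\}$. The cost density of these modes is at most $C\chi_0^2q/d+O(1)$, with $C$ independent of $\eta$.

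We keep only the modes whose support meets $\{q>\sqrt\eps,\ d>\eps\}$. For each $l\ge1$ there are $\Lambda/\gamma+O(1)$ of them. So the total cost is at most $(\K_\partial+C\eta)\Lambda+o(\Lambda)$.

\emph{Step 2: upper bound.} The modes we kept satisfy (b) and (c). Each amplitude has the form $\sqrt q\,\chi_l\,\Xi$, where $\Xi$ vanishes near $\partial\Om$. On its support,
\[
|D^k\Xi|\le CL^{-k}\quad(k\le2),\qquad\kappa\approx L^{-1/2},\qquad q\ge\sqrt\eps/C,\qquad d\ge\eps/C .
\]
Replace $q$ in the amplitudes by a mollification at scale $\eps^{2/3}$, and define $w_\eps\in\A^0$ by \eqref{w}. All integrals below are over the union of the supports.

The first term of \eqref{square} is now $\mu+O(\sqrt\eps)$ in $L^2$, and the remainder there is $O(\eps q/L)$. In \eqref{u} let $H_\Psi$ be the sum of those terms of \eqref{G} which contain a factor $D\Xi$. Then $|DH_\Psi|\le Cq/L$ and $|k||G_\Psi-H_\Psi|\le C$. By the computation leading to \eqref{residual}, the stretching term is at most
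\[
C\eps+C\eps^2\int q^2L^{-2}\le C\eps .
\]

Up to errors bounded in $L^2$, \eqref{dw} still holds, with $\partial_t$ acting only on the factors $\Xi$. Indeed the new error terms are $O(1+\sqrt{\eps q}\,L^{-1}+\eps\sqrt q\,L^{-3/2})$. When we square the main terms, the oscillating contributions have the form $\int p\,e^{i\Psi/\sqrt\eps}$, with $|p|+L|Dp|\le Cq/L$. One integration by parts bounds their sum by $C\sqrt\eps\int qL^{-3/2}\le C$. So the tension and bending terms add up to $\eps$ times the total cost, plus $o(\eps\Lambda)$. As $\eta$ is arbitrary, the upper bound follows.

\emph{Step 3: the strain near the edge.} Let $(u,w)$ be a minimizer for $i=1$. By Step 2, each term in \eqref{excess} is $O(\eps\Lambda)$. Put $\lambda=\eps\Lambda^3$. We claim that
\begin{equation}\label{edge}
\int_{\{d>\lambda\}}\vartheta\,\frac{(\n^\perp\cdot Dw)^2}{d}\,dx=2\Lambda\int_{\partial\Om}\vartheta\,mc^2\,d\mathcal H^1+o(\Lambda)
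\end{equation}
for every smooth $\vartheta$ supported near $\partial\Om$, and hence for every continuous one.

Let $\psi=\vartheta F(d)$, where $F\in C^{1,1}$ vanishes on $[0,\lambda]$ and $F''(t)=1/t$ for $t>\lambda$. Since $\cof D^2\psi$ is orthogonal to $\E(u-u_0)$,
\[
\int_\Om\cof D^2\psi:\big(\tfrac12Dw\otimes Dw-\mu\big)=\int_\Om\cof D^2\psi:(\DD(u,w)-A_0)=O\big(\sqrt{\eps\Lambda/\lambda}\big).
\]
Moreover $\cof D^2\psi=\vartheta F''(d)\,\n^\perp\otimes\n^\perp+\Lambda S_\eps$, where the $S_\eps$ are continuous, uniformly bounded, and converge locally uniformly in $\Om$. Thus \eqref{edge} follows from Lemma \ref{slack}.

\emph{Step 4: lower bound.} Since $w=0$ on $\partial\Om$, we have (\cite[Section 3.1]{Gr})
\[
\Big|\int_\Om\det D^2w\Big|\le C\int_{\partial\Om}|Dw|^2\le C\|Dw\|\,\|Dw\|_{H^1}\le C\sqrt{\Lambda/\eps}.
\]
So the bending term equals $\frac12B\eps^2\|D^2w\|^2+o(\eps)$.

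Fix $\eta>0$ and a point $x_0\in\partial\Om$ with $m(x_0)>0$. Since $c(x_0)>0$, the functions $d$ and $y=\theta$ are $C^{1,1}$ coordinates on a patch $U=\{0<d<r,\ y\in I\}\subset W$ adjacent to $x_0$. In these coordinates
\[
|\partial_dw|=|\partial_\tau w|/c,\qquad|\partial_yw|=|\n^\perp\cdot Dw|/(sc).
\]
We take $U$ so small that $s$, $\tau$ and $\n$ oscillate by less than $\eta$ on it. Let $X=\partial_y+c_0\partial_d$ be the constant vector field which equals $s^{-1}\partial_\e$ at $x_0$.

Set $\tilde w=\chi(y)\zeta(d)w$, extended by zero. Here $\chi\in C_c^\infty(I)$ and $\zeta\in C_c^\infty([0,r))$ take values in $[0,1]$, $\zeta=1$ near $0$, and $d\,|\zeta'(d)|\le\eta$. With norms taken in the variables $(d,y)$ on $U$, Hardy's inequality gives
\begin{equation}\label{cut}
\|\partial_d\tilde w\|\le(1+2\eta)\|\partial_dw\|,\qquad\text{while}\qquad\|X^2\tilde w\|\le(1+C\eta)\|s^{-2}D^2w\|+O(1).
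\end{equation}

Let $z$ be the mollification of $\tilde w$ at scale $\delta=\eps\Lambda$, with a kernel supported in $\{0<d<\delta\}$. Then $z=0$ for $d\le0$. Taking the Fourier transform in $y$ and using \eqref{coulomb}, we get
\[
\iint\frac{(\partial_yz)^2}d\le\|\partial_dz\|\,\|\partial_y^2z\|\le\|\partial_d\tilde w\|\,\|\partial_y^2z\| .
\]
On $\{d>\delta\}$ we use $|\partial_y^2z|\le|X^2z|+C|D\partial_dz|$. On $\{d<\delta\}$ the $L^2$ norm of $\partial_y^2z$ is at most $C\delta^{-2}\|\tilde w\|_{L^2(d<\delta)}\le C\delta^{-1}\|\partial_d\tilde w\|$. Together these give
\[
\|\partial_y^2z\|\le\|X^2\tilde w\|+C\delta^{-1}\|\partial_d\tilde w\| .
\]
Now $\delta^{-1}\|\partial_d\tilde w\|^2\le C$, and
\[
\iint_{\{d>\lambda\}}\frac{(\partial_yz-\partial_y\tilde w)^2}{d}\le C\frac{\delta^2}\lambda\|D^2\tilde w\|^2\le C .
\]
Hence
\[
\iint_{\{d>\lambda\}}\frac{(\partial_y\tilde w)^2}d\le\|\partial_d\tilde w\|\,\|X^2\tilde w\|+o(\Lambda).
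\]
We return to the variable $x$ and use \eqref{cut} and \eqref{edge}:
\begin{align*}
\frac1{2\eps}\int_U\big(s(\partial_\tau w)^2+B\eps^2|D^2w|^2\big)dx
&\ge(1-C\eta)\int_{U\cap\{d>\lambda\}}\frac{\sqrt{Bs}}c\,\chi^2\zeta^2\,\frac{(\n^\perp\cdot Dw)^2}d\,dx-o(\Lambda)\\
&=(1-C\eta)\,2\sqrt B\,\Lambda\int_{\partial\Om\cap\overline U}\chi^2m\sqrt s\,c\,d\mathcal H^1-o(\Lambda).
\end{align*}
We sum over finitely many disjoint patches which cover $\partial\Om\cap\{m>0\}$ up to a set of small length. Letting $\chi\uparrow1$ and $\eta\to0$ completes the proof.
\end{proof}

\section{Selection of wavelengths and examples}\label{s5}

The limit functional $\I$ allows any distribution of wavenumbers. We show that its minimizers are purely atomic on each ray.

\begin{theorem}[\textbf{quantization of wavenumbers}]\label{discrete}
Under the hypotheses of Theorem \ref{free}, let $\G_\eps(u_\eps,w_\eps)=M^2_\eps+o(\eps)$, and let $\omega=\int\omega_R\,d\theta(R)$ be a weak limit point of $\omega_\eps[w_\eps]$. Then for a.e.\ ray $R$
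\[
\omega_R=\sum_ja_j^2\,dt\otimes\delta_{\kappa_j},\qquad a_j\in H^1(R),\qquad0<\kappa_1<\kappa_2<\cdots,
\]
where the sequence $\kappa_j=\kappa_j(R)$ is finite or tends to infinity. It is infinite if $\sqrt m\notin H^1(R)$, in particular if $m$ vanishes linearly at an end of $R$.
\end{theorem}
\begin{proof}
By Theorem \ref{free} and Lemma \ref{rays}, we may assume that $\omega_R$ has least energy on $R$. Write $R=(0,|R|)$ with $q(0)=0$.

Let $\pi$ be the marginal of $\omega_R$ in $\kappa$. Disintegrating the equation $\partial_t\omega_R=2\kappa v\,\omega_R$, we find
\[
\omega_R=a_\kappa(t)^2\,dt\,\pi(d\kappa),\qquad a_\kappa\in H^1(R),\qquad\|a_\kappa\|=1,\qquad a_\kappa'=\kappa va_\kappa .
\]
By Fatou's lemma, for $\pi$-a.e.\ $\kappa$ the function $a_\kappa$ vanishes at each end of $R$ where $q$ does. So it is not constant, which gives $\pi(\{0\})=0$. The energy equals $\int\CC_\kappa(a_\kappa)\,d\pi$.

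\emph{Step 1: the multiplier.} Let $\mathcal D$ be the space of functions in $H^1(R)$ which vanish near each end where $q=0$. Let $\langle\cdot,\cdot\rangle_\kappa$ be the bilinear form of $\CC_\kappa$. Since $a_\kappa(0)=0$, we have $\CC_\kappa(a_\kappa g)\le C\|g\|_{H^1}^2\CC_\kappa(a_\kappa)$, uniformly in $\kappa$. This justifies the differentiations below, and allows us to define for $g,b\in\mathcal D$
\[
V(g)=\int\langle a_\kappa,a_\kappa g/q\rangle_\kappa\,d\pi(\kappa),\qquad Q_\kappa(b)=\CC_\kappa(b)-V(b^2).
\]
Fix $\kappa_0>0$ and $b\in\mathcal D$. Multiply every $a_\kappa$ by $(1-\delta b^2/q)^{1/2}$ and add the mode $(\sqrt\delta\,|b|,\kappa_0)$. For small $\delta>0$ this gives a spectrum. Minimality yields
\begin{equation}\label{pos}
Q_{\kappa_0}\ge0\ \text{ on }\mathcal D,\qquad\text{for every }\kappa_0>0 .
\end{equation}

Next let $S\subset(0,\infty)$ be a bounded Borel set, $q_S=\int_Sa_\kappa^2\,d\pi\in H^1(R)$, and $g\in\mathcal D$. Multiplying $a_\kappa$ by $(1+\delta g(\mathbf 1_S(\kappa)-q_S/q))^{1/2}$ gives a spectrum for small $\delta$ of either sign. Hence
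\[
\int_S\langle a_\kappa,a_\kappa g\rangle_\kappa\,d\pi=V(gq_S)=\int_SV(ga_\kappa^2)\,d\pi .
\]
By separability, for $\pi$-a.e.\ $\kappa$ we have $\langle a_\kappa,a_\kappa g\rangle_\kappa=V(ga_\kappa^2)$ for all $g\in\mathcal D$. Taking $g=\beta^2$ gives the ground state representation
\begin{equation}\label{ground}
Q_\kappa(a_\kappa\beta)=\kappa^{-2}\int_Ra_\kappa^2(\beta')^2\qquad\text{for all }\beta\in\mathcal D .
\end{equation}

\emph{Step 2: analyticity in $\kappa$.} Put $N_1(b)=\int(b')^2$ and $N_0(b)=B\int s^3b^2\le CN_1(b)$. Let $\mathcal X$ be the Hilbert completion of $\mathcal D$ for the form $Q_1+N_1$. The forms
\[
Q_\kappa=Q_1+(\kappa^{-2}-1)N_1+(\kappa^2-1)N_0
\]
define bounded operators $\mathcal L_\kappa$ on $\mathcal X$, which depend analytically on $\kappa\ne0$. The form $N_0$ is compact by Rellich's theorem. By \eqref{pos},
\[
Q_\kappa+3\kappa^2N_0=Q_{2\kappa}+\tfrac34\kappa^{-2}N_1
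\]
is coercive on $\mathcal X$. So $\mathcal L_\kappa$ is a Fredholm operator for every $\kappa>0$. The same identity shows that $Q_\kappa$ itself is coercive for small $\kappa$.

An analytic family of Fredholm operators on a connected open subset of $\mathbb C$ which is invertible at one point is invertible outside a discrete set (\cite[Section XI.8]{GGK}). We apply this in a complex neighborhood of $(0,\infty)$. It follows that $\Sigma=\{\kappa>0:\ker\mathcal L_\kappa\ne0\}$ has no accumulation point in $[0,\infty)$.

\emph{Step 3: $\pi$ is carried by $\Sigma$.} Let $\kappa$ satisfy \eqref{ground}. Take $\beta_n\in\mathcal D$ with $|\beta_n'|\le n$, equal to $1$ except within distance $2/n$ of the ends where $q=0$. Since $a_\kappa\in H^1$ vanishes at these ends, $\int a_\kappa^2(\beta_n')^2\to0$ and $a_\kappa\beta_n\to a_\kappa$ in $H^1$. By \eqref{ground}, $a_\kappa\beta_n$ is a Cauchy sequence in $\mathcal X$. Its limit $b$ satisfies $N_1(b)=\|a_\kappa'\|^2>0$ and $Q_\kappa(b)=0$. By \eqref{pos}, $b\in\ker\mathcal L_\kappa$. Hence $\kappa\in\Sigma$.

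Finally, if there are only finitely many atoms, then $\sqrt m=s(\sum a_j^2)^{1/2}\in H^1(R)$.
\end{proof}

We close with three families of regular tension fields. On a simply connected set, $\sigma=\cof D^2\varphi$ and $\mu$ come from a displacement $u_0$ exactly when
\begin{equation}\label{compat}
\Delta^2\varphi=E\,\dv\dv\cof\mu .
\end{equation}
The load $\sigma\n$ is safe if some $\psi\in C^2(\bOm)$ satisfies $\psi=|D\psi|=0$ on $\partial\Om$ and $D^2\psi[\tau,\tau]>0$ on $Z$. Indeed, one can take $\bar\sigma=\sigma+\delta\cof D^2\psi$ with $\delta$ small.

\begin{example}[\textbf{the annulus}]
Let $\Om=\{R_1<r<R_2\}$, with normal tractions $p_1,p_2>0$ such that $p_1R_1<p_2R_2$ and $p_1/p_2>2R_2^2/(R_1^2+R_2^2)$. The load is safe: take $r\bar\sigma_{rr}$ affine. The tension field is regular (\cite{DSV}, \cite{M}). For some $R_0\in(R_1,R_2)$ we have $W=\{R_1<r<R_0\}$, and there
\[
s=\frac{p_1R_1}r,\qquad m=\frac sE\log\frac{R_0}r .
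\]
Theorem \ref{free} gives back the type of limit found in \cite{M}. All rays carry the same convex problem, so the average of the $\omega_R$ is again optimal. By the proof of Theorem \ref{discrete}, the angular wavenumbers of minimizers, multiplied by $\sqrt\eps$, concentrate on a single sequence tending to infinity. If the edges are supported, the excess energy is instead
\[
\Big(\frac{4\pi\sqrt B}E\,R_1\,p_1^{3/2}\log\frac{R_0}{R_1}+o(1)\Big)\,\eps|\log\eps| .
\]
\end{example}

\begin{example}[\textbf{a wrinkled island in a plate of any shape}]
Let $\Om$ contain the closed unit disc. Put $G(z)=(z-1)_+^3/(96z^2)$, and let $H$ be the primitive of $G$ with $H(1)=0$. Define
\[
\varphi=\frac p2x_2^2-\frac{x_2^4}{24}+H(|x|^2)+2x_1^2\,G(|x|^2),\qquad m=\frac{(1-|x|^2)_+}{2E},\qquad\e=(0,1).
\]
Then $\varphi\in C^{2,1}$, and both sides of \eqref{compat} equal $x_1^2\,\mathcal H^1|_{\{|x|=1\}}-\mathbf 1_{\{|x|<1\}}$. For $|x|>1$ the functions $G,G',G''$ are positive, and
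\[
\varphi_{,11}=6G+24x_1^2G'+8x_1^4G'',\qquad\varphi_{,12}=12x_1x_2G'+8x_1^3x_2G'' .
\]
So $\varphi_{,12}^2\le C\varphi_{,11}$ on $\bOm$. If $p$ is large, $\sigma=\cof D^2\varphi$ is therefore positive definite outside the closed disc. Inside it is uniaxial, with $s=p-x_2^2/2$. The load $\sigma\n$ is safe: take $\psi\in C_c^\infty(\Om)$ equal to $x_1^2$ near the disc. The rays are the horizontal chords of the disc, and they shrink to points at the poles. For all three boundary conditions \eqref{expansion} holds with
\[
\K=\frac{c_*\sqrt B}E\int_{-1}^1(1-x_2^2)\sqrt{p-x_2^2/2}\;dx_2 ,
\]
where $c_*=\inf\big\{\sum\|a_j'\|\|a_j\|:\ \sum a_j^2=1-t^2\text{ on }(-1,1)\big\}$.
\end{example}

\begin{example}[\textbf{prescribed rays and free boundary}]
Take any analytic, divergence free stress $s\,\tau\otimes\tau=\cof D^2\varphi_0$ with $s>0$ near a point. Take any analytic curve through that point, transversal to $\tau$, with signed distance $\varrho$.

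On $\{\varrho>0\}$, solve $\Delta^2\varphi=0$ with $\varphi=\varphi_0+\varrho^3+O(\varrho^4)$ by the Cauchy-Kovalevskaya theorem, and set $\mu=0$. There $\det D^2\varphi=6s(\partial_\tau\varrho)^2\varrho+O(\varrho^2)>0$. On $\{\varrho<0\}$, set $\varphi=\varphi_0$ and solve \eqref{compat} for $m$, again by Cauchy-Kovalevskaya, with data $m=0$ and $E(\partial_\tau\varrho)^2\partial_\varrho m=-6$ on the curve. Then \eqref{compat} holds across the curve, and $m>0$ for small $\varrho<0$.

Let $\Om$ be a small disc $B_r(x_0)$ which meets $\{\varrho<0\}$ in a shallow cap. The function $\psi=(r^2-|x-x_0|^2)^2$ shows that the load is safe, so the tension field is regular. Thus every analytic pattern of rays, with every transversal analytic free boundary, occurs locally in a plate to which Theorems \ref{free}, \ref{supported} and \ref{discrete} apply.
\end{example}

\end{document}
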